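\documentclass[letterpaper, 12pt]{amsart}

\usepackage[margin = 1in]{geometry}
\usepackage{mathtools}
\usepackage[colorlinks = true, linkcolor = blue, citecolor = blue]{hyperref}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}
\theoremstyle{plain} \newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition} \newtheorem*{remark*}{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bx}{{\boldsymbol{x}}}
\newcommand{\bz}{{\boldsymbol{z}}}
\newcommand{\bu}{{\boldsymbol{u}}}
\newcommand{\bff}{{\boldsymbol{f}}}
\newcommand{\bF}{{\boldsymbol{F}}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\title[Rational approximation by the pigeonhole principle]{Rational
  approximation of affine subspaces by the pigeonhole principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

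\begin{abstract}
  Ram\'irez, Simmons, and S\"uess proved that the divergence half of
  Khintchine's theorem holds on affine coordinate subspaces of
  dimension two or more. We give a short, self-contained proof, which
  consists of applying the pigeonhole principle and adding up the
  lengths of disjoint intervals. It covers all coordinate lines as
  well. With one application of Taylor's formula it extends to all
  $C^2$ submanifolds of positive dimension, and so it proves the
  corresponding conjecture for general affine subspaces.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and results}
\label{sec:results}

In \emph{simultaneous Diophantine approximation} one approximates
several real numbers by fractions with a common denominator. Write
$\norm{\bz}$ for the distance from $\bz\in\RR^d$ to $\ZZ^d$ in the
supremum norm. Given $\psi:\NN\to\RR^+$, we call $\bz$
\emph{$\psi$-approximable} if the inequality $\norm{q\bz} < \psi(q)$
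has infinitely many solutions $q\in\NN = \{1,2,\dots\}$. The
divergence half of \emph{Khintchine's theorem}~\cite{Khintchine} says
that almost every $\bz\in\RR^d$ has this property, provided that
\begin{equation}
  \label{eq:div}
  \psi \text{ is nonincreasing}
  \qquad\text{and}\qquad
  \sum_{q\in\NN}\psi(q)^d = \infty.
\end{equation}

One may ask whether this survives when some of the coordinates are
frozen, that is, when $\bz$ is confined to an \emph{affine coordinate
  subspace}. Up to the order of the coordinates, this is a set
$\{\bx\}\times\RR^k$ with $\bx\in\RR^{d - k}$. Such a subspace, or any
other submanifold of $\RR^d$, is of \emph{Khintchine type for
  divergence} if \eqref{eq:div} implies that almost all of its points,
for the induced Lebesgue measure, are $\psi$-approximable.

Following work of Ram\'irez~\cite{Ramirez} on hyperplanes, Ram\'irez,
Simmons, and S\"uess~\cite[Theorem~1]{RSS} answered the question
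positively for all $\bx$ when $k\geq 2$. They reduce it to Gallagher's
version of Khintchine's theorem for nonmonotonic
functions~\cite{Gallagher}, which fails in dimension one. For $k = 1$
they give a separate argument, based on ubiquity, a lattice point
count, and a zero-one law, which requires the dual Diophantine type of
$\bx$ to be less than $d$~\cite[Theorem~2(ii)]{RSS}. They offer these
results in support of the conjecture that every affine subspace (of
positive dimension) is of Khintchine type for divergence.
Alvey~\cite{Alvey} and Huang~\cite[Theorem~2.1]{Huang} later proved
this under Diophantine conditions on the matrix that parametrizes the
subspace.

The purpose of this note is to prove the theorem of~\cite{RSS} from
first principles. The proof uses no earlier metric theorem, no overlap
estimate, and no zero-one law, and it treats lines along with the
other cases.

\begin{theorem}\label{thm:subspaces}
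  For all $1\leq k\leq d$ and all $\bx\in\RR^{d - k}$, the subspace
  $\{\bx\}\times\RR^k$ is of Khintchine type for divergence.
\end{theorem}

\begin{remark*}
  Theorem~\ref{thm:subspaces} contains Theorems~1 and~2(ii)
  of~\cite{RSS}, and for $k = d$ it is the divergence half of
  Khintchine's theorem. The remaining result of~\cite{RSS},
  Theorem~2(i), is a pointwise statement that follows at once from
  Khintchine's transference principle. We do not revisit it.
\end{remark*}

The same argument, applied along tangent lines, settles the conjecture
and somewhat more.

\begin{theorem}\label{thm:manifolds}
  All $C^2$ submanifolds of $\RR^d$ of positive dimension are of
  Khintchine type for divergence. In particular, so are all affine
  subspaces of positive dimension.
\end{theorem}

\begin{remark*}
  For nondegenerate manifolds, this is due to
  Beresnevich--Dickinson--Velani~\cite{BDVcurves} (planar curves),
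  Beresnevich~\cite{Beresnevich} (analytic manifolds), and
  Beresnevich--Datta~\cite{BD} (the general case). Those papers also
  treat Hausdorff measures, and the last treats inhomogeneous
  approximation; we address neither. To our knowledge,
  Theorem~\ref{thm:manifolds} is new in the stated generality, as is
  the case $k = 1$ of Theorem~\ref{thm:subspaces} for unrestricted
  $\bx$.
\end{remark*}

The idea is to study a closed set $E$ of non-approximable points on a
line through its complementary intervals, or \emph{gaps}. Each good
rational approximation forces a gap around itself, and the pigeonhole
principle puts such an approximation near every point of $E$. If $E$
had positive measure, the lengths of the gaps inside a bounded
interval would add up to infinity.

Several ingredients come from earlier work. The covering that we get
from the pigeonhole principle is a form of Dirichlet's theorem, and it
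is also the starting point for lines in~\cite[\S4]{RSS}. The values of
$\psi$ are sorted dyadically in~\cite[Lemma~4]{RSS}, as they are here.
The linearization in \S\ref{sec:manifolds} is that of the
Dirichlet-type theorem of
Beresnevich--Lee--Vaughan--Velani~\cite[Theorem~4]{BLVV}. Bounding a
set by means of its holes is the idea of porosity, which
Koivusalo--Ward~\cite{KW} combine with a Dirichlet-type theorem to
bound the dimension of sets of badly approximable points on manifolds.
Our contribution is Lemma~\ref{lem:gaps}. It plays the part of a
ubiquity theorem~\cite{BDVlimsup}, but it accepts Dirichlet's covering
as it stands, with radii that depend on the denominator. There is
therefore no need to show that small denominators contribute little,
which is the step that requires a Diophantine condition
in~\cite[\S4]{RSS}.

\section{Proof of Theorem~\ref{thm:subspaces}: Affine coordinate
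  subspaces}\label{sec:subspaces}

Let $\lambda$ denote Lebesgue measure on $\RR$. The following lemma
concerns a set that stays \textbf{far} from all fractions in a family,
yet comes \textbf{close} to some of them.

\begin{lemma}\label{lem:gaps}
  Let $E\subseteq[0,1]$ be closed, let
  $P_1\supseteq P_2\supseteq\cdots$ be subsets of $\ZZ\times\NN$, and
  let $M_n,N_n$ $(n\in\NN)$ be nonnegative integers. Say that a pair
  $(p,q)$ has \emph{level $n$} if $(p,q)\in P_n$ and $q\leq N_n$; a
  pair may have several levels. Suppose that for all $y\in E$ and
  $n\in\NN$:
  \begin{enumerate}
  \item[\textup{\textbf{(F)}}] every pair of level $n$ satisfies
    $\abs{qy - p}\geq 2^{-n}$;
  \item[\textup{\textbf{(C)}}] if $M_n\geq 1$, then some pair of level
    $n$ satisfies $\abs{qy - p} < 1/M_n$.
  \end{enumerate}
  If $\sum_{n\in\NN} 2^{-n}M_n = \infty$, then $\lambda(E) = 0$.
\end{lemma}

\begin{proof}
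  The pairs given by \textbf{(C)} have $p/q\in[-1,2]$, so we may
  delete from every $P_n$ the pairs with $p/q\notin[-1,2]$. Call the
  components of $(-2,3)\setminus E$ \emph{gaps}. They are disjoint
  open intervals of total length at most $5$. By \textbf{(F)}, if
  $(p,q)$ has level $n$, then the open interval with center $p/q$ and
  radius $2^{-n}/q$ is contained in a gap $G$. We then say that the
  pair \emph{lies in} $G$, and we ignore the gaps in which no pair
  lies.

  Let $n_G$ be the least level of a pair lying in $G$, and let $q_G$
  be the least denominator among the pairs of level $n_G$ lying in
  $G$. Then
  \begin{equation}
    \label{eq:length}
    \lambda(G)\geq \frac{2^{1 - n_G}}{q_G}.
  \end{equation}
  The key point is that \emph{every} pair $(p,q)$ lying in $G$,
  whatever its level $n$, has $q\geq q_G$. Indeed, $n\geq n_G$ gives
  $(p,q)\in P_{n_G}$. If $q < q_G$, then also $q\leq N_{n_G}$, so the
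  pair has level $n_G$, contrary to the choice of $q_G$.

  Suppose that $M_n\geq 1$. By \textbf{(C)} and the previous
  paragraph, each $y\in E$ is within $1/(q_G M_n)$ of some gap $G$
  with $n_G\leq n$. Since $y\notin G$, it belongs to one of the two
  intervals of length $1/(q_G M_n)$ that adjoin $G$. Hence
  \[
    M_n\lambda(E)\leq \sum_{G\,:\,n_G\leq n}\frac{2}{q_G},
  \]
  and this is trivially true when $M_n = 0$. Multiplying by $2^{-n}$
  and summing, we get
  \[
    \sum_{n\in\NN}2^{-n}M_n\lambda(E)
    \leq \sum_G \frac{2}{q_G}\sum_{n\geq n_G}2^{-n}
    = 2\sum_G \frac{2^{1 - n_G}}{q_G}
    \overset{\eqref{eq:length}}{\leq} 2\sum_G\lambda(G)\leq 10.
  \]
  Therefore $\lambda(E) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subspaces}]
  Let $\psi$ satisfy \eqref{eq:div}. The $\psi$-approximable points
  form a $\ZZ^d$-periodic Borel set. So by Fubini's theorem it is
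  enough to fix $\bx\in\RR^{d - 1}$ and show that $(\bx,y)$ is
  $\psi$-approximable for almost all $y\in[0,1]$. (When $d = 1$, read
  $\norm{q\bx}$ as $0$.) If $\inf\psi > 0$, then every point is
  $\psi$-approximable by Dirichlet's theorem. We may thus assume that
  $\psi(q)\to 0$ and, after changing finitely many values, that
  $\psi\leq 1$.

  Consider the closed set
  \[
    E = E(\psi) = \left\{y\in[0,1] : \norm{q(\bx,y)}\geq\psi(q)
      \text{ for all } q\in\NN\right\}.
  \]
  If $y\in[0,1]$ is irrational and $(\bx,y)$ is not
  $\psi$-approximable, then this inequality fails for only finitely
  many $q$, and its left side never vanishes. So $y\in E(\psi/m)$ for
  some $m\in\NN$. As $\psi/m$ satisfies the same assumptions as
  $\psi$, it suffices to prove that $\lambda(E) = 0$.

  We apply Lemma~\ref{lem:gaps} with
  $P_n = \{(p,q) : \norm{q\bx} < 2^{-n}\}$ and
  \begin{equation}
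    \label{eq:MN}
    N_n = \#\{q\in\NN : \psi(q)\geq 2^{-n}\},
    \qquad
    M_n = \lfloor 2^{-n(d - 1)}N_n\rfloor.
  \end{equation}
  The required series diverges, because
  \begin{equation}
    \label{eq:series}
    1 + \sum_{n\in\NN}2^{-n}M_n
    \geq \sum_{n\in\NN}2^{-nd}N_n
    = \sum_{q\in\NN}\ \sum_{n\,:\,2^{-n}\leq\psi(q)}2^{-nd}
    \geq \sum_{q\in\NN}\left(\frac{\psi(q)}{2}\right)^d = \infty.
  \end{equation}
  Now fix $y\in E$ and $n\in\NN$.

  For \textbf{(F)}, let $(p,q)$ have level $n$. Since $q\leq N_n$ and
  $\psi$ is nonincreasing, we have
  $\norm{q(\bx,y)}\geq\psi(q)\geq 2^{-n}$. But
  $\norm{q\bx} < 2^{-n}$, so $\abs{qy - p}\geq\norm{qy}\geq 2^{-n}$.

  For \textbf{(C)}, let $M_n\geq 1$ and cut $[0,1)^d$ into half-open
  boxes with sides $2^{-n},\dots,2^{-n},1/M_n$. There are
  $2^{n(d - 1)}M_n\leq N_n$ boxes, so two of the points $j(\bx,y)$,
  $0\leq j\leq N_n$, fall in the same box modulo $\ZZ^d$. The
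  difference $q$ of their indices satisfies $1\leq q\leq N_n$,
  $\norm{q\bx} < 2^{-n}$, and $\abs{qy - p} < 1/M_n$ for some
  $p\in\ZZ$.

  Thus the lemma applies, and $\lambda(E) = 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:manifolds}: General subspaces and
  manifolds}\label{sec:manifolds}

We now allow the base point $\bx$ to vary with $y$.

\begin{lemma}\label{lem:curves}
  Let $d\geq 2$, let $\bff:\RR\to\RR^{d - 1}$ be a $C^2$ map whose
  first and second derivatives are bounded by $K$ in the supremum
  norm, and let $\psi$ satisfy \eqref{eq:div}. Then $(\bff(y),y)$ is
  $\psi$-approximable for almost all $y\in\RR$.
\end{lemma}

\begin{proof}
  After an integer translation of $y$, we need only consider
  $y\in[0,1]$. As in \S\ref{sec:subspaces}, we may assume that
  $1\geq\psi(q)\to 0$, and by passing to the functions $\psi/m$ it
  suffices to show that the closed set
  \[
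    E = \left\{y\in[0,1] : \norm{q(\bff(y),y)}\geq(1 + 2K)\psi(q)
      \text{ for all } q\in\NN\right\}
  \]
  is null. We apply Lemma~\ref{lem:gaps} with the nested sets
  \[
    P_n = \left\{(p,q) : \norm{q\bff(p/q)} < (1 + K)2^{-n}\right\}.
  \]
  Define $N_n$ and $M_n$ by \eqref{eq:MN}, but replace $M_n$ by $0$
  whenever $M_n < 2^{n/2}$. This removes at most
  $\sum_n 2^{-n/2} < \infty$ from the series $\sum_n 2^{-n}M_n$, which
  therefore still diverges by \eqref{eq:series}. Fix $y\in E$ and
  $n\in\NN$.

  For \textbf{(F)}, suppose that $(p,q)$ has level $n$ and
  $\abs{qy - p} < 2^{-n}$. By the mean value theorem,
  \[
    \norm{q\bff(y)}\leq\norm{q\bff(p/q)} + K\abs{qy - p}
    < (1 + 2K)2^{-n}.
  \]
  Hence $\norm{q(\bff(y),y)} < (1 + 2K)2^{-n}\leq(1 + 2K)\psi(q)$,
  contradicting $y\in E$.

  For \textbf{(C)}, suppose that $M_n\geq 1$, so that
  $M_n\geq 2^{n/2}$. Write $\{t\}$ for the fractional part of $t$, and
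  use the boxes of \S\ref{sec:subspaces} with the points
  \[
    \big(j\bff(y) - \{jy\}\bff'(y),\ \{jy\}\big),
    \qquad 0\leq j\leq N_n.
  \]
  Two of them, with indices $i < j$, fall in the same box modulo
  $\ZZ^d$. Put $q = j - i$,
  $p = \lfloor jy\rfloor - \lfloor iy\rfloor$, and
  $\theta = qy - p = \{jy\} - \{iy\}$. Then
  \[
    1\leq q\leq N_n,
    \qquad \abs{\theta} < 1/M_n\leq 2^{-n/2},
    \qquad \norm{q\bff(y) - \theta\bff'(y)} < 2^{-n}.
  \]
  Since $p/q = y - \theta/q$, Taylor's formula in each coordinate
  gives
  \[
    \big|q\bff(p/q) - q\bff(y) + \theta\bff'(y)\big|_\infty
    \leq\frac{K\theta^2}{2q}\leq K2^{-n}.
  \]
  Thus $(p,q)\in P_n$, which proves \textbf{(C)}. By
  Lemma~\ref{lem:gaps}, $\lambda(E) = 0$.
\end{proof}

It remains to slice the manifold into curves.

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
  Let the manifold have dimension $k$. The case $k = d$ follows from
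  Theorem~\ref{thm:subspaces}, so let $1\leq k < d$. By the implicit
  function theorem, the manifold is a countable union of pieces which,
  after a permutation of the coordinates, have the form
  \[
    \left\{(\bF(\bu,y),\bu,y) : \bu\in U,\ y\in I\right\}.
  \]
  Here $U\subseteq\RR^{k - 1}$ is a compact box (a point if $k = 1$),
  $I$ is a compact interval, and $\bF$ is a $C^2$ map from a
  neighborhood of $U\times I$ to $\RR^{d - k}$. The null sets of such
  a piece correspond to the Lebesgue null sets of $U\times I$.

  Fix $\bu\in U$. Multiplying by a smooth cutoff function, we see that
  $y\mapsto(\bF(\bu,y),\bu)$ agrees on $I$ with a compactly supported
  $C^2$ map $\bff:\RR\to\RR^{d - 1}$. So if $\psi$ satisfies
  \eqref{eq:div}, then by Lemma~\ref{lem:curves} the point
  $(\bF(\bu,y),\bu,y)$ is $\psi$-approximable for almost all $y\in I$.
  This holds for every $\bu\in U$, and the result follows from
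  Fubini's theorem.
\end{proof}

\begin{thebibliography}{BLVV17}

\bibitem[Alv20]{Alvey}
  D.~C. Alvey, \emph{A Khintchine type theorem for affine subspaces},
  arXiv:2002.06221.

\bibitem[Ber12]{Beresnevich}
  V.~Beresnevich, \emph{Rational points near manifolds and metric
    Diophantine approximation}, Ann. of Math. (2) \textbf{175} (2012),
  187--235.

\bibitem[BD25]{BD}
  V.~Beresnevich and S.~Datta, \emph{Rational points near manifolds
    and Khintchine theorem}, arXiv:2505.01227.

\bibitem[BDV06]{BDVlimsup}
  V.~Beresnevich, D.~Dickinson, and S.~Velani, \emph{Measure theoretic
    laws for lim sup sets}, Mem. Amer. Math. Soc. \textbf{179} (2006),
  no.~846.

\bibitem[BDV07]{BDVcurves}
  V.~Beresnevich, D.~Dickinson, and S.~Velani, \emph{Diophantine
    approximation on planar curves and the distribution of rational
    points}, Ann. of Math. (2) \textbf{166} (2007), 367--426.

\bibitem[BLVV17]{BLVV}
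  V.~Beresnevich, L.~Lee, R.~C. Vaughan, and S.~Velani,
  \emph{Diophantine approximation on manifolds and lower bounds for
    Hausdorff dimension}, Mathematika \textbf{63} (2017), 762--779;
  arXiv:1712.03761.

\bibitem[Gal65]{Gallagher}
  P.~X. Gallagher, \emph{Metric simultaneous diophantine
    approximation. II}, Mathematika \textbf{12} (1965), 123--127.

\bibitem[Hua22]{Huang}
  J.-J. Huang, \emph{Extremal affine subspaces and
    Khintchine--Jarn\'ik type theorems}, arXiv:2208.04255.

\bibitem[Khi26]{Khintchine}
  A.~Khintchine, \emph{Zur metrischen Theorie der diophantischen
    Approximationen}, Math. Z. \textbf{24} (1926), 706--714.

\bibitem[KW26]{KW}
  H.~Koivusalo and B.~Ward, \emph{Porosity in Diophantine
    approximation}, arXiv:2611.00257.

\bibitem[Ram15]{Ramirez}
  F.~A. Ram\'irez, \emph{Khintchine types of translated coordinate
    hyperplanes}, Acta Arith. \textbf{170} (2015), 243--273;
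  arXiv:1405.7277.

\bibitem[RSS17]{RSS}
  F.~A. Ram\'irez, D.~S. Simmons, and F.~S\"uess, \emph{Rational
    approximation of affine coordinate subspaces of Euclidean space},
  Acta Arith. \textbf{177} (2017), 91--100. Numbering follows
  arXiv:1510.05012.

\end{thebibliography}

\end{document}
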